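# Unique continuation for eigenvalue problems of the fractional $p$- and $(p,q)$-Laplace operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s\in(0,1)$ and $p>2$. We prove that a nontrivial weak solution of $|(-\Delta)^s_pu|\le\Lambda|u|^{p-1}$ in an open set $\Omega\subset\mathbb R^d$ can vanish neither to infinite order at a point of $\Omega$ nor on a subset of $\Omega$ of positive measure. It satisfies a doubling inequality, a negative power of $|u|$ is locally integrable, and its nodal set locally has dimension less than $d$. Both unique continuation properties also hold for all solutions, of any sign, of
$$(-\Delta)^{s_1}_pu+(-\Delta)^{s_2}_qu=\alpha|u|^{p-2}u+\beta|u|^{q-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^d\setminus\Omega,$$
when $\Omega$ is bounded, $0<s_2<s_1<1$ and $2<q<p$. As an application, every min-max eigenvalue of the fractional $p$-Laplacian with $p>2$ is strictly monotone in the domain and in the weight.

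## 1. Introduction and Main Results

This article is about the zeros of solutions of the eigenvalue problem
$$(-\Delta)^{s_1}_pu+(-\Delta)^{s_2}_qu=\alpha|u|^{p-2}u+\beta|u|^{q-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^d\setminus\Omega,\tag{EV}$$
and of its analogue with one operator. Here $0<s_2<s_1<1<q<p$, $\alpha,\beta\in\mathbb R$, and
$$(-\Delta)^s_pu(x)=\mathrm{P.V.}\int_{\mathbb R^d}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{d+sp}}\,dy.$$

Biswas and Sk [2] studied the positive solutions of (EV), following the local theory of Bobkov and Tanaka [3]. One of their basic tools is the strong maximum principle: a nontrivial nonnegative solution is nonzero a.e. in $\Omega$. It says nothing about sign-changing solutions, such as higher eigenfunctions [14] or the Dancer–Fučík eigenfunctions [16] that motivate (EV). For these, the substitute is *unique continuation*. One asks whether a solution must be trivial if it vanishes on an open set (the weak property), to infinite order at a point (the strong property), or on a set of positive measure (the measurable property).

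For local linear equations, Garofalo and Lin [11] obtained all three properties from a doubling inequality. De Figueiredo and Gossez [7] showed that the measurable property is equivalent to the strict monotonicity of eigenvalues in the weight. For $p$-harmonic functions, unique continuation is known in the plane [15]. In higher dimensions it has long been an outstanding question, see [12].

For the linear fractional Laplacian, the strong and measurable properties were proved by Fall and Felli [8] and Rüland [18], under conditions on the potential. Their proofs pass to a linear elliptic extension problem and do not apply when $p\ne2$. The connection with strict monotonicity is due to Frassu and Iannizzotto [10]. For $p\neq 2$, Iannizzotto [13] proved strict monotonicity results for the first two eigenvalues.

For a single operator $(-\Delta)^s_p$, the weak property follows at once from M. Riesz's uniqueness theorem [17] applied to $|u|^{p-2}u$, and we claim no novelty for it. We also recall recent notes of Prasad and of Grube, building on work of Berger and Schilling, on this property and on a pointwise variant in a restricted range of parameters; we have not been able to consult them. The measurable property cannot be obtained in this way, since a nonzero function can vanish together with its Riesz potential on a set of positive measure [1].

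We have two goals.

**(a)** For $p>2$, we prove the strong and measurable properties and a doubling inequality for $(-\Delta)^s_p$, in every dimension and for every $s\in(0,1)$.

**(b)** We prove the strong and measurable properties for (EV) when $q>2$, and the weak property for all $1<q<p$.

As usual, $W^{s,p}_0(\Omega)$ denotes the space of functions in $W^{s,p}(\mathbb R^d)$ that vanish a.e. outside $\Omega$. Equations are understood weakly, with
$$\langle(-\Delta)^s_pu,\varphi\rangle=\frac12\iint\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))(\varphi(x)-\varphi(y))}{|x-y|^{d+sp}}\,dx\,dy,\qquad\varphi\in C_c^\infty(\Omega).$$

**Definition 1.1.** Let $\Omega\subset\mathbb R^d$ be open.

- A function $u$ is of **class (S)** if $u\in W^{s,p}_{\rm loc}(\Omega)\cap L^\infty_{\rm loc}(\Omega)$, $\int_{\mathbb R^d}|u|^{p-1}(1+|y|)^{-d-sp}dy<\infty$, and for some $\Lambda\geq 0$,
$$(-\Delta)^s_pu=f\ \text{ in }\Omega,\qquad|f|\le\Lambda|u|^{p-1}.$$
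- A function $u$ is of **class (D)** if $\Omega$ is bounded, $u\in W^{s_1,p}_0(\Omega)\cap L^\infty(\mathbb R^d)$, and for some $\Lambda\geq 0$,
$$(-\Delta)^{s_1}_pu+(-\Delta)^{s_2}_qu=f\ \text{ in }\Omega,\qquad|f|\le\Lambda\big(|u|^{p-1}+|u|^{q-1}\big).$$

Every weak solution of (EV) is of class (D). Indeed, it is bounded by the Moser iteration of [2, Theorem 4.1] applied to $u^+$ and $u^-$. Likewise, on bounded sets, class (S) contains the Dirichlet eigenfunctions of $(-\Delta)^s_p$ with bounded weights and the Dancer–Fučík eigenfunctions.

Our first theorem gives the strong and measurable properties.

**Theorem 1.2.** *Let $u$ be of class (S) with $p>2$, or of class (D) with $q>2$. Assume one of the following:*

1. *for some $z\in\Omega$ and every $N$, $\int_{B_r(z)}|u|=O(r^N)$ as $r\to0$;*
2. *the set $\{x\in\Omega:u(x)=0\}$ has positive measure.*

*Then $u=0$ a.e. in $\mathbb R^d$.*

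For one operator there is a quantitative form.

**Theorem 1.3.** *Let $u\not\equiv0$ be of class (S) with $p>2$, and let $Q\subset\Omega$ be compact. There are $C,r_0,\gamma>0$, depending on $u$ and $Q$, such that*
$$\|u\|_{L^\infty(B_{2r}(z))}\le\frac{C}{|B_r|}\int_{B_r(z)}|u|\quad\text{for all }z\in Q,\ 0<r\le r_0,\qquad\text{and}\qquad\int_Q|u|^{-\gamma}<\infty.$$
*Moreover, $\{u=0\}\cap Q$ has upper Minkowski dimension less than $d$.*

For two operators even the weak property needs an argument, because the two nonlocal terms could cancel. It holds for all the exponents considered in [2].

**Theorem 1.4.** *Let $1<q<p$. A function of class (D) that vanishes in a ball contained in $\Omega$ vanishes a.e. in $\mathbb R^d$.*

To state the application, let $\Omega$ be bounded and let $g\in L^\infty(\Omega)$ with $g>0$ a.e. Put $\Sigma(\Omega)=\{u\in W_0^{s,p}(\Omega):\langle(-\Delta)^s_pu,u\rangle=1\}$. The $k$-th min-max eigenvalue is defined by
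$$\frac1{\lambda_k(\Omega,g)}=\sup_A\ \min_{u\in A}\int_\Omega g|u|^p,$$
where $A$ runs over the compact symmetric subsets of $\Sigma(\Omega)$ of Krasnoselskii genus at least $k$.

**Theorem 1.5.** *Let $p>2$. Let $\Omega_1\subset\Omega_2$ be nonempty bounded open sets, and let $0<g_1\le g_2$ be bounded on $\Omega_2$. If $\Omega_2\setminus\Omega_1$ or $\{g_1<g_2\}$ has positive measure, then*
$$\lambda_k(\Omega_2,g_2)<\lambda_k(\Omega_1,g_1)\quad\text{for every }k\ge1.$$

**Remark 1.6.** (i) No regularity or connectedness of $\Omega$ is required.

(ii) If $(-\Delta)^s_pu=0$ in $\Omega$ and $p>2$, Theorems 1.2 and 1.3 apply to $u-c$ for each constant $c$. Thus all level sets of $u$ in $\Omega$ are null, unless $u$ is constant in $\mathbb R^d$.

(iii) We do not prove Theorem 1.2 for $p\le2$ or $q\le2$, nor Theorem 1.3 for two operators.

The proof rests on a superlinear feedback. Near a zero of high order, the equation with one operator takes the form
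$$D\,u\approx F,\qquad D(x)=(p-1)\int\frac{|u(y)|^{p-2}}{|x-y|^{d+sp}}\,dy>0,\qquad F(x)=\int\frac{|u(y)|^{p-2}u(y)}{|x-y|^{d+sp}}\,dy.$$
If $u$ vanishes to infinite order, the Taylor series of $F$ vanishes, and then $F$ is essentially as flat as $|u|^{p-1}$. Since $p-1>1$, a bound $|u|\le(A|x|)^\tau$ improves to one with exponent close to $(p-1)\tau$. The loss is only polynomial in $\tau$, so $A$ stays bounded under iteration, and $u$ vanishes in a ball.

Subtracting a Taylor polynomial from the kernel is a classical device in linear unique continuation [19, 20]. Our selection of blow-up scales is of the kind used in [21].

Section 2 contains the kernel expansion and the local estimates. Section 3 proves Theorem 1.4, and Section 4 carries out the iteration. Theorems 1.2 and 1.3 are proved in Section 5, and Theorem 1.5 in Section 6.

## 2. Preliminaries

**Notation:**

- The index $i$ takes the value $1$ in class (S), where $s_1=s$, and the values $1,2$ in class (D). We put $p_1=p$ and $p_2=q$.
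- $n_i=s_ip_i$, $\ n=n_1=\max_in_i$, $\ \kappa=\min_ip_i-1$, and $b=d+n$.
- $J_i(t)=|t|^{p_i-2}t$ and $K_i(h)=c_i|h|^{-d-n_i}$, with fixed constants $c_i>0$. Initially $c_i=1$.
- $B_r=B_r(0)$, and $O(r^\infty)$ means $O(r^N)$ for every $N$.
- $[\,\cdot\,]_{s,p,B}$ is the Gagliardo seminorm on $B$, and $C,c$ are positive constants that may change from line to line.

Both classes consist of weak solutions of
$$\sum_i\mathrm{P.V.}\int J_i(u(x)-u(y))K_i(x-y)\,dy=f(x)\ \text{ in }\Omega,\qquad|f|\le\Lambda\sum_i|u|^{p_i-1}.\tag{2.1}$$
A solution of (2.1) is always assumed to satisfy the integrability conditions of class (S) for each pair $(s_i,p_i)$. Dilations only change $c_i$ and $\Lambda$.

### 2.1. Expansion of the kernels

For $|x|<|y|$, the generating function of the Gegenbauer polynomials and the bound $|C_k^\lambda|\le C_k^\lambda(1)=\binom{k+2\lambda-1}{k}$ on $[-1,1]$ give
$$K_i(x-y)=\sum_{k\ge0}K_{i,k}(x,y),\qquad|K_{i,k}(x,y)|\le C(k+1)^b\frac{|x|^k}{|y|^{d+n_i+k}}.\tag{2.2}$$
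Here $K_{i,k}(\cdot,y)$ is the homogeneous Taylor term of degree $k$ at $x=0$.

Let $Y$ be a real homogeneous harmonic polynomial of degree $l$. Hobson's formula $Y(\partial)[\phi(|y|^2)]=2^lY(y)\phi^{(l)}(|y|^2)$ gives, with $(a)_j=\Gamma(a+j)/\Gamma(a)$,
$$Y(\partial)\Delta^j|y|^{-d-n_i}=(-2)^l4^j\Big(\frac{d+n_i}2\Big)_{j+l}\Big(1+\frac{n_i}2\Big)_j\ \frac{Y(y)}{|y|^{d+n_i+2j+2l}}.\tag{2.3}$$

We need Riesz's theorem in a form that allows polynomial growth.

**Lemma 2.1.** *Fix $i$ and $N\in\mathbb N$. Let $w$ vanish near $0$ and satisfy $\int|w||y|^{-d-n_i-N}dy<\infty$. If $\int w(y)K_{i,k}(\cdot,y)\,dy\equiv0$ for all $k\ge N$, then $w=0$ a.e.*

*Proof.* The hypothesis says that $w$ annihilates every derivative of $K_i$ of order at least $N$. Put $h(r)=\int_{\mathbb S^{d-1}}w(r\omega)Y(\omega)\,d\omega$. By (2.3),
$$\int_0^\infty h(r)\,r^{-n_i-l-2j-1}\,dr=0\qquad\text{for all }j\ge N.$$
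In the variable $t=r^{-2}$, the measure $h(r)r^{-n_i-l-2N-1}dr$ is finite, has bounded support, and has all moments equal to zero. Hence $h=0$ by the Weierstrass theorem. Since $Y$ is arbitrary, $w=0$. ∎

### 2.2. Local estimates

In this subsection all $p_i>2$. Let $u$ solve (2.1), and let $B_{4\ell}(z)\Subset\Omega$ with $\ell\le1$. We define the *field* and the *damping* produced by the exterior of this ball:
$$F_{z,\ell}(x)=\sum_i\int_{|y-z|>4\ell}J_i(u(y))K_i(x-y)\,dy,$$
$$D_{z,\ell}=\sum_i\int_{|y-z|>4\ell}|u(y)|^{p_i-2}K_i(z-y)\,dy.$$

**Lemma 2.2.** *Let $M>0$ and $|u|\le M$ in $B_{4\ell}(z)$. Put*
$$S=\sum_iM^{p_i-1}\ell^{-n_i},\quad\omega_i=\frac{M^{p_i-1}\ell^{-n_i}}S,\quad\Phi=\|F_{z,\ell}\|_{L^\infty(B_{3\ell}(z))},\quad v=\frac{u(z+\ell\,\cdot)}M.$$
*The following hold, with constants independent of $u,z,\ell,M$.*

(i) *$D_{z,\ell}\,\|u\|_{L^\infty(B_{2\ell}(z))}\le C(\Phi+S)$.*

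(ii) *For each $L\ge1$ there is $\varepsilon>0$ such that, if $\Phi\le LS$ and $\int_{B_4}|v|\le\varepsilon$, then $|v|\le1/L$ in $B_2$.*

(iii) *$\sum_i\omega_i[v]^{p_i}_{s_i,p_i,B_{5/2}}\le C(1+\Phi/S)$.*

(iv) *For $\varphi\in C_c^\infty(B_2)$,*
$$\Big|\int F_{z,\ell}(z+\ell x)\varphi(x)\,dx\Big|\le CD_{z,\ell}\int|u(z+\ell x)\varphi(x)|\,dx+C_\varphi S^{1/p}(\Phi+S)^{1-1/p}.$$

*Proof.* For $y\notin B_{4\ell}(z)$ write
$$J_i(u(x)-u(y))=-J_i(u(y))+(p_i-1)\,u(x)\int_0^1|tu(x)-u(y)|^{p_i-2}dt.$$
The last integral is comparable to $|u(x)|^{p_i-2}+|u(y)|^{p_i-2}$. After rescaling and dividing by $S$, the equation becomes
$$\mathcal Nv+av=\hat F+\hat f\quad\text{in }B_3,\tag{2.4}$$
where
$$\langle\mathcal Nv,\psi\rangle=\sum_i\frac{\omega_i}2\iint_{B_4\times B_4}J_i(v(x)-v(y))(\psi(x)-\psi(y))K_i(x-y)\,dx\,dy,$$
$\hat F=F_{z,\ell}(z+\ell\,\cdot)/S$, $|\hat f|\le\Lambda$, and
$$c\hat D\le a\le C(\hat D+1),\qquad\hat D=D_{z,\ell}M/S.\tag{2.5}$$

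Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=0$ in $B_2$, and $\chi=1$ outside $B_{5/2}$. For $t>0$, test (2.4) with $\psi=(v-t-\chi)^+\mathbf 1_{B_4}$, which is supported in $\overline{B_{5/2}}$.

Let $0<\eta\le1$. On the pairs with $|x-y|\le\eta$ we use the monotonicity inequality
$$\big[J_i(v(x)-v(y))-J_i(\chi(x)-\chi(y))\big](\psi(x)-\psi(y))\ge0.$$
Since $p_i>2$, we also have
$$\big|J_i(\chi(x)-\chi(x+h))+J_i(\chi(x)-\chi(x-h))\big|\le C|h|^{p_i}.$$
So these pairs contribute at least $-C\int\psi$, with $C$ independent of $\eta$. It follows that
$$\int\psi\,\big(av+T_\eta-\Phi/S-C\big)\,dx\le0,\tag{2.6}$$
where
$$T_\eta(x)=\sum_i\omega_i\int_{B_4\setminus B_\eta(x)}J_i(v(x)-v(y))K_i(x-y)\,dy.$$
If the bracket in (2.6) is positive on $\{\psi>0\}$, then $\psi=0$, and so $v\le t$ in $B_2$. The same argument applies to $-v$.

(i) We may assume $\hat D>0$. Take $\eta=1$, so that $|T_1|\le C$. On $\{\psi>0\}$ we have $av\ge c\hat Dt$. The bracket is therefore positive when $t$ is a large multiple of $(1+\Phi/S)/\hat D$.

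(ii) Take $t=1/L$. The set $\{|v|>t/2\}\cap B_4$ has measure at most $2L\varepsilon$. Hence, on $\{\psi>0\}$, we have $av\ge0$ and
$$T_\eta\ge\sum_i\omega_i\Big[(t/2)^{p_i-1}\int_{B_1\setminus B_\eta}K_i-CL\varepsilon\,\eta^{-d-n_i}\Big].$$
Since $\sum_i\omega_i=1$, the bracket is positive if we choose first $\eta$ and then $\varepsilon$ small.

(iii) Test (2.4) with $\zeta^pv$, where $\zeta\in C_c^\infty(B_3)$, $0\le\zeta\le1$, and $\zeta=1$ in $B_{5/2}$. If $\zeta(x)\ge\zeta(y)$, then $|v|\le1$, $p_i\le p$ and Young's inequality give
$$J_i(v(x)-v(y))\big((\zeta^pv)(x)-(\zeta^pv)(y)\big)\ge\tfrac12\zeta(x)^p|v(x)-v(y)|^{p_i}-C|\zeta(x)-\zeta(y)|^{p_i}.$$
Dropping the nonnegative term $\int a\zeta^pv^2$ proves (iii).

(iv) By (iii) and Hölder's inequality, $|\langle\mathcal Nv,\varphi\rangle|\le C_\varphi(1+\Phi/S)^{1-1/p}$. Insert this and (2.5) in (2.4), and multiply by $S$. ∎

## 3. Weak unique continuation

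Suppose that a solution of (2.1) vanishes in $B_\rho\subset\Omega$, and put $w_i=J_i(u)$. Then $f=0$ in $B_\rho$, and the equation reads
$$\sum_i\int w_i(y)K_i(x-y)\,dy=0\qquad\text{for }x\in B_\rho.\tag{3.1}$$
In class (S), Lemma 2.1 gives $u=0$.

In class (D) the two terms have to be separated. For nonresonant orders this is the entanglement principle of Feizmohammadi and Lin [9], and Case 1 below is a short proof of it for compactly supported functions. For resonant orders we use the nonlinear relation between $w_1$ and $w_2$.

**Proof of Theorem 1.4:** After a translation, (3.1) holds. The functions $w_1,w_2$ are bounded and supported in an annulus. Put $\nu=n_1-n_2>0$. For $Y$ as in (2.3), define
$$h_i(r)=\int_{\mathbb S^{d-1}}w_i(r\omega)Y(\omega)\,d\omega,\qquad\hat h_i(\xi)=\int_0^\infty h_i(r)\,r^{\xi-1}dr.$$
The functions $\hat h_i$ are entire, and $|\hat h_i(\xi)|\le Ce^{C|\operatorname{Re}\xi|}$.

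Apply $Y(\partial)\Delta^j$ to (3.1) at $x=0$. By (2.3), there is $c>0$ such that at the points $\xi=-n_2-l-2j$, $j\ge0$,
$$\hat h_2(\xi)=-c\,G(\xi)\,\hat h_1(\xi-\nu),\qquad G(\xi)=\frac{\Gamma\big(\frac{d+l+\nu-\xi}2\big)\Gamma\big(\frac{2-l+\nu-\xi}2\big)}{\Gamma\big(\frac{d+l-\xi}2\big)\Gamma\big(\frac{2-l-\xi}2\big)}.\tag{3.2}$$
In the half-plane $\operatorname{Re}\xi\le-n_2-l$, the function $G$ is holomorphic and grows polynomially.

Carlson's theorem states that a holomorphic function of exponential type in the closed right half-plane, of type less than $\pi$ on the imaginary axis, vanishes if it vanishes at the nonnegative integers. Applied in the variable $j$, it shows that (3.2) is an identity of meromorphic functions on $\mathbb C$. There are three cases.

**Case 1: neither $\nu$ nor $\nu-d$ is an even integer.** At $\xi=2-l+\nu+2j$, $j\ge0$, the numerator of $G$ has a pole and the denominator is finite. Since $\hat h_2$ is entire, $\hat h_1(2-l+2j)=0$ for all $j\ge0$. The Weierstrass theorem gives $h_1=0$. As $Y$ is arbitrary, $w_1=0$.

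**Case 2: $\nu$ and $d$ are odd integers.** Let $\xi=\frac{d+\nu}2+\mathrm it$ with $t\in\mathbb R\setminus\{0\}$, so that $\bar\xi=d+\nu-\xi$. The reflection formula gives
$$G(\xi)=\left|\frac{\Gamma(\frac{l+\xi}2)}{\Gamma(\frac{l+\xi-\nu}2)}\right|^2\frac{\sin\frac\pi2(l+\xi)}{\sin\frac\pi2(l+\xi-\nu)}.$$
The last quotient equals $\pm\tan\frac\pi2(l+\xi)$. It is purely imaginary, because $\operatorname{Re}(l+\xi)$ is an integer. By Plancherel's theorem and (3.2),
$$\int_0^\infty h_1h_2\,r^{d-1}dr=-\frac c{2\pi}\int_{\mathbb R}G(\xi)\,|\hat h_1(\xi-\nu)|^2\,dt.$$
The left side is real and the right side is purely imaginary, so both vanish. Summing over an orthonormal basis of spherical harmonics gives
$$0=\int w_1w_2=\int|u|^{p+q-2}.$$

**Case 3: $\nu=2k$ is an even integer.** Now $K_1=c\,\Delta^kK_2$ away from the origin, with $c>0$. By (3.1), the compactly supported distribution $c\Delta^kw_1+w_2$ and its $K_2$-potential both vanish in $B_\rho$. Lemma 2.1, applied to its mollifications, shows that this distribution is zero. Thus $w=w_1$ satisfies
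$$c\,\Delta^kw=-|w|^{\vartheta-1}w\ \text{ in }\mathbb R^d,\qquad\vartheta=\frac{q-1}{p-1}\in(0,1).$$
In particular $w\in H^{2k}(\mathbb R^d)$. Since $w$ has compact support,
$$\int(x\cdot\nabla w)\,\Delta^kw=\Big(k-\frac d2\Big)\int w\,\Delta^kw.$$
Substituting the equation, we obtain
$$\Big(\frac d{\vartheta+1}-\frac d2+k\Big)\int|w|^{\vartheta+1}=0.$$
The coefficient is positive, so $w=0$. ∎

## 4. Vanishing of infinite order

From now on all $p_i>2$, so that $\kappa>1$. We state the main step for sequences, because it will also be applied to blow-ups.

**Proposition 4.1.** *Let $v_j$ solve (2.1) in $B_1$, with the same $c_i$ and $\Lambda$. Put*
$$H_k^j(x)=\sum_i\int_{|y|>1}J_i(v_j(y))K_{i,k}(x,y)\,dy,\qquad\mu(r)=\limsup_{j\to\infty}\|v_j\|_{L^\infty(B_r)}.$$
*Assume that for some $L$ and all $j,k$,*
$$\|v_j\|_{L^\infty(B_1)}+\sum_i\int_{|y|>1}|v_j|^{p_i-2}K_i\le L,\qquad\int_{B_1}|v_j|\ge\frac1L,\qquad|H_k^j(x)|\le L(k+1)^b|x|^k.\tag{4.1}$$
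*Assume also that $J_i(v_j)\to w_i$ weakly-$\ast$ in $L^\infty(B_1)$ and that $H^j_k\to H_k$ for each $k$.*

*If $\mu(r)=O(r^\infty)$, then $\mu(r)=0$ for some $r>0$, and*
$$H_k(x)+\sum_i\int_{B_1}w_i(y)K_{i,k}(x,y)\,dy=0\qquad\text{for all }k\ge0.\tag{4.2}$$

*Proof.* We have $|w_i|\le C\mu(r)^\kappa$ in $B_r$, so the integrals in (4.2) converge. For $0\le R<1$ define the homogeneous polynomials
$$F_k^R(x)=H_k(x)+\sum_i\int_{R<|y|<1}w_i(y)K_{i,k}(x,y)\,dy.\tag{4.3}$$
For $R>0$ put $F^R=\sum_kF_k^R$ in $B_R$. By (2.2) and (4.1), the field of $v_j$ produced by the exterior of $B_R$ converges to $F^R$ locally uniformly in $B_R$.

**Step 1: proof of (4.2).** Suppose that some $F_k^0$ is nonzero, and take the least such $k$. Since $\mu(r)=O(r^\infty)$, each derivative of $F^{4\ell}$ is bounded in $B_{3\ell}$ uniformly as $\ell\to0$. For the same reason, the coefficients of $F^{4\ell}_{k'}-F^0_{k'}$ are $O(\ell^\infty)$ for each $k'$. Taylor's formula gives
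$$\ell^{-k}F^{4\ell}(\ell x)\to F_k^0(x)\quad\text{uniformly in }B_3.$$

Now apply Lemma 2.2(iv) to $v_j$, with $z=0$ and $M=\|v_j\|_{L^\infty(B_{4\ell})}+1/j$. By (4.1), $D_{0,\ell}\le C\ell^{-n}$. Letting $j\to\infty$, we get, for $\varphi\in C_c^\infty(B_2)$,
$$\Big|\int F^{4\ell}(\ell x)\varphi(x)\,dx\Big|\le C_\varphi\Big(\ell^{-n}\mu(4\ell)+\big(\ell^{-n}\mu(4\ell)^\kappa\big)^{1/p}\Big)=O(\ell^\infty).$$
Hence $F_k^0=0$, a contradiction. This proves (4.2), and gives a second formula for $F_k^R$:
$$F_k^R(x)=-\sum_i\int_{|y|<R}w_i(y)K_{i,k}(x,y)\,dy.\tag{4.4}$$

**Step 2: the field controls $\mu$.** By (4.1), the set $\{|v_j|>c\}\cap B_1$ has measure at least $c$. Choose $r_0\le1/4$ so small that at least half of this set lies outside $B_{2r_0}$. Then the damping of $v_j$ satisfies $D_{z,\ell}\ge c$ whenever $B_{4\ell}(z)\subset B_{2r_0}$.

Let $R\le2r_0$, $\ell\le R/8$ and $|z|\le R-4\ell$. In $B_{3\ell}(z)$, the fields of $v_j$ produced by the exteriors of $B_{4\ell}(z)$ and of $B_R$ differ by at most $C\ell^{-n}\|v_j\|^\kappa_{L^\infty(B_R)}$. Apply Lemma 2.2(i) at all such $z$ and let $j\to\infty$. We obtain
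$$\mu(R-4\ell)\le C\|F^R\|_{L^\infty(B_{R-\ell})}+C\ell^{-n}\mu(R)^\kappa.\tag{4.5}$$

**Step 3: improvement of the order.** Suppose that
$$\mu(r)\le(Ar)^\tau\quad\text{for }0<r\le1,\tag{4.6}$$
where $\tau>\max\{1,\frac{n+1}{\kappa-1}\}$ and $Ar_0\ge\max\{1,\mu(1)\}$. In this step, constants are independent of $A$ and $\tau$. Put $\tau'=\kappa\tau-n-1$, so that $\tau'>\tau$. By (4.6),
$$|w_i(y)|\,|y|^{-n_i}\le CA^{\kappa\tau}|y|^{\tau'+1}\quad\text{in }B_1.$$

For $k\le\tau'$ we use (4.4) and (2.2):
$$|F_k^R(x)|\le C(k+1)^bA^{\kappa\tau}|x|^k\int_0^R\rho^{\tau'-k}d\rho\le C(k+1)^bA^{\kappa\tau}R^{\tau'}\Big(\frac{|x|}R\Big)^k.$$
For $k>\tau'$ we use (4.3), (2.2) and (4.1), and reach the same bound:
$$|F_k^R(x)|\le C(k+1)^bA^{\kappa\tau}|x|^k\Big(1+\int_R^1\rho^{\tau'-k}d\rho\Big)\le C(k+1)^bA^{\kappa\tau}R^{\tau'}\Big(\frac{|x|}R\Big)^k.$$
Summing over $k$ yields
$$\|F^R\|_{L^\infty(B_{R-\ell})}\le C(R/\ell)^{b+1}A^{\kappa\tau}R^{\tau'}.$$

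Given $r\le r_0$, choose $R=r/(1-\frac1{2\tau})$ and $\ell=R/(8\tau)$. Then $R\le2r_0$, $R-4\ell=r$, and $R^{\tau'}\le e^\kappa r^{\tau'}$. So (4.5) gives, with $C\ge1$,
$$\mu(r)\le C\tau^{b+1}A^{\kappa\tau}r^{\tau'}=(A'r)^{\tau'},$$
where
$$\log A'=\Big(1+\frac{n+1}{\tau'}\Big)\log A+\frac{\log(C\tau^{b+1})}{\tau'}.\tag{4.7}$$
Since $A'\ge A$, this bound on $\mu(r)$ also holds for $r_0\le r\le1$. Thus (4.6) holds with $(A',\tau')$ in place of $(A,\tau)$.

**Step 4: iteration.** Since $\mu(r)=O(r^\infty)$, (4.6) holds for some admissible pair $(A_0,\tau_0)$. Step 3 produces pairs $(A_h,\tau_h)$, $h\in\mathbb N$, with $\tau_h$ growing geometrically. The series $\sum_h(1+\log\tau_h)/\tau_h$ converges, so (4.7) shows that $A_\infty=\sup_hA_h$ is finite. Letting $h\to\infty$ in (4.6) gives $\mu(r)=0$ for $r<1/A_\infty$. ∎

**Corollary 4.2.** *Let $u$ be of class (S) or (D), and let $z\in\Omega$. If $\|u\|_{L^\infty(B_r(z))}=O(r^\infty)$, then $u=0$ a.e. in $\mathbb R^d$.*

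*Proof.* After a translation and a dilation, $z=0$ and $B_2\subset\Omega$. If $u\not\equiv0$ in $B_1$, the constant sequence $v_j=u$ satisfies (4.1), by (2.2) and the integrability of $u$ at infinity. So in either case $u$ vanishes near $z$, and Section 3 gives $u=0$. ∎

## 5. Nodal sets and the doubling inequality

Let $u\not\equiv0$ be of class (S) or (D). Fix a compact set $Q\subset\Omega$ and $R_0\in(0,1]$ with $2R_0<\operatorname{dist}(Q,\mathbb R^d\setminus\Omega)$. Put
$$m(z,r)=\|u\|_{L^\infty(B_r(z))}.$$
By Section 3 and compactness, $\inf_{z\in Q}m(z,r)>0$ for each $r\in(0,R_0]$. Constants may now depend on $u$ and $Q$.

**Definition 5.1.** Let $\tau>0$ be a non-integer. A radius $\ell\le R_0$ is *$\tau$-good at $z$* if
$$m(z,r)\le2(r/\ell)^\tau m(z,\ell)\quad\text{for }\ell\le r\le R_0.$$
A radius $\ell\in[a,R_0]$ is *$\tau$-extremal above $a$* if
$$m(z,\ell)\ell^{-\tau}\ge\tfrac12\sup_{a\le r\le R_0}m(z,r)r^{-\tau}.$$

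Extremal radii always exist, and they are good. We also put
$$S(z,\ell)=\sum_im(z,\ell)^{p_i-1}\ell^{-n_i},\qquad\delta(z,\ell)=\frac{D_{z,\ell}\,m(z,\ell)}{S(z,\ell)}.$$

At a good radius the field is a polynomial up to a controlled error. To see this, let $\ell$ be $\tau$-good at $z\in Q$, and fix an integer $N>(p-1)\tau$. Then
$$\sum_i\int_{|y-z|>\ell}\frac{|u(y)|^{p_i-1}}{|y-z|^{d+n_i+N}}\,dy\le C\,S(z,\ell)\,\ell^{-N}.\tag{5.1}$$
On $|y-z|<R_0$ this follows from the definition of a good radius. The rest of the integral is bounded, while $S(z,\ell)\ell^{-N}\ge c$ because $m(z,\ell)\ge c\ell^\tau$.

Let $P_{z,\ell}$ be the Taylor polynomial of degree $N-1$ at $0$ of $F_{z,\ell}(z+\ell\,\cdot)/S(z,\ell)$. For $R\ge1$ with $4R\ell\le R_0$,
$$\Big|\frac{F_{z,R\ell}(z+\ell x)}{S(z,\ell)}-P_{z,\ell}(x)\Big|\le C_R\qquad\text{for }x\in B_{3R}.\tag{5.2}$$
Indeed, (5.1) bounds the derivatives of order $N$, and the annulus $4\ell<|y-z|<4R\ell$ changes the Taylor coefficients by at most $C_R$.

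**Lemma 5.2.** *Let $z_j\in Q$, and let $\ell_j\to0$ be $\tau$-good at $z_j$. Put*
$$v_j=\frac{u(z_j+\ell_j\,\cdot)}{m(z_j,\ell_j)},\qquad\delta_j=\delta(z_j,\ell_j),\qquad P_j=P_{z_j,\ell_j}.$$

(i) *We have $\liminf_j\int_{B_4}|v_j|>0$.*

(ii) *If $\delta_j\to\infty$, then for large $j$ there is a $\tau$-good radius at $z_j$ in $[\theta\ell_j,\ell_j/2]$. Here $\theta\in(0,1/2)$ depends only on $u,Q,\tau$.*

(iii) *If $(\delta_j)$ is bounded, then $(P_j)$ is bounded and $(v_j)$ is precompact in $L^1(B_4)$.*

*Proof.* Write $\|P\|=\|P\|_{L^\infty(B_3)}$. We apply Lemma 2.2 at the radius $R\ell_j$ with $M=2(4R)^\tau m(z_j,\ell_j)$, and use (5.2). Part (i) of that lemma, with $R=1$, gives
$$\delta_j\le C(\|P_j\|+1).\tag{5.3}$$
Part (iv), together with $D_{z_j,R\ell_j}\le D_{z_j,\ell_j}$, gives for $\varphi\in C_c^\infty(B_{2R})$
$$\Big|\int P_j\varphi\Big|\le C\delta_j\int|v_j\varphi|+C_{R,\varphi}(1+\|P_j\|)^{1-1/p},$$
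where the first constant does not depend on $R$.

Suppose that $\|P_j\|\to\infty$ along a subsequence. Passing to a further subsequence, $P_j/\|P_j\|\to P$ with $\|P\|=1$. By the last inequality and (5.3),
$$\Big|\int P\varphi\Big|\le C\liminf_j\frac{\delta_j}{\|P_j\|}\int|v_j\varphi|\le C\liminf_j\int|v_j\varphi|\quad\text{for all }\varphi\in C_c^\infty(\mathbb R^d).\tag{5.4}$$

(i) Suppose that $\int_{B_4}|v_j|\to0$ along a subsequence. Along it $(P_j)$ is bounded, since otherwise (5.4) gives $P=0$. Lemma 2.2(ii) then yields $\|v_j\|_{L^\infty(B_2)}\to0$. This contradicts $\|v_j\|_{L^\infty(B_1)}=1$.

(ii) By (5.3), $\|P_j\|\to\infty$. Every subsequence has a further subsequence along which (5.4) holds, and then
$$\|P\|_{L^\infty(B_\rho)}\le C\liminf_j\|v_j\|_{L^\infty(B_\rho)}\qquad\text{for all }\rho>0.$$
For $\rho\ge1$ the right side is at most $C\rho^\tau$, so $\deg P\le\lfloor\tau\rfloor$. Taking $\rho=\theta<1$, we get $\liminf_j\|v_j\|_{L^\infty(B_\theta)}\ge c\,\theta^{\lfloor\tau\rfloor}$.

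Since $\lfloor\tau\rfloor<\tau$, we can fix $\theta$ so small that, for large $j$,
$$m(z_j,\theta\ell_j)>4(2\theta)^\tau m(z_j,\ell_j).$$
On the other hand, $m(z_j,r)r^{-\tau}\le2^{\tau+1}m(z_j,\ell_j)\ell_j^{-\tau}$ for $\ell_j/2\le r\le R_0$. Hence every $\tau$-extremal radius above $\theta\ell_j$ is smaller than $\ell_j/2$.

(iii) If $(P_j)$ were unbounded, the first inequality in (5.4) would give $P=0$. So $(P_j)$ is bounded. Apply Lemma 2.2(iii) with $R=2$. For each $j$ some $\omega_i$ is at least $1/2$, and for this $i$ we get $[v_j]_{s_i,p_i,B_5}\le C$. The compact Sobolev embedding finishes the proof. ∎

**Proof of Theorem 1.2:** Suppose that $u\not\equiv0$. Let $z\in\Omega$ and $Q=\{z\}$. By Corollary 4.2, there is a non-integer $\tau$ for which $m(z,r)r^{-\tau}$ is unbounded as $r\to0$. Extremal radii above $1/j$ then give $\tau$-good radii $\ell_j\to0$. By Lemma 5.2(i),
$$\int_{B_{4\ell_j}(z)}|u|\ge c\,\ell_j^d\,m(z,\ell_j)\ge c\,\ell_j^{d+\tau}.$$
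This excludes the first assumption.

Moreover, $|u|\le C\,m(z,\ell_j)$ in $B_{4\ell_j}(z)$, so $|\{u\ne0\}\cap B_{4\ell_j}(z)|\ge c\,\ell_j^d$. Thus no point of $\Omega$ is a density point of $\{u=0\}$. By the Lebesgue density theorem, this excludes the second assumption. ∎

**Proof of Theorem 1.3:** There is now one operator, so $\delta(z,r)=m(z,r)^{2-p}r^nD_{z,r}$. We first prove that
$$m(z,2r)\le C_0\,m(z,r)\qquad\text{for }z\in Q,\ 0<r\le R_0/2.\tag{5.5}$$
Suppose instead that
$$\frac{m(z_j,r_j)}{m(z_j,2r_j)}\to0,\qquad z_j\to z_*\in Q.\tag{5.6}$$
Then $r_j\to0$.

**Step 1: choice of the scale.** By Corollary 4.2, we can choose a non-integer $\tau_0>n/(p-2)$ for which $m(z_*,r)r^{-\tau_0}$ is unbounded. Let $\ell_j$ be $\tau_0$-extremal above $r_j$ at $z_j$. For fixed $r$ and large $j$ we have $m(z_j,2r)\ge m(z_*,r)$. So the suprema defining $\ell_j$ tend to infinity, and $\ell_j\to0$. Let $v_j,\delta_j,P_j$ be as in Lemma 5.2.

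For $r_j\le r\le\ell_j$, extremality gives $m(z_j,r)\le2(r/\ell_j)^{\tau_0}m(z_j,\ell_j)$. With $\sigma=\tau_0(p-2)-n>0$, it follows that
$$\delta(z_j,r)\ge c\,(\ell_j/r)^\sigma\int_{|y|>4r/\ell_j}|v_j|^{p-2}K_1\,dy.$$
Consequently,
$$\delta(z_j,r)\ge c\,\delta_j\ \text{ on }[r_j,\ell_j],\qquad\delta(z_j,r)\ge c\,(\ell_j/r)^\sigma\ \text{ on }[r_j,c\ell_j].\tag{5.7}$$
The second bound uses Lemma 5.2(i) and the boundedness of $v_j$ in $B_4$.

**Step 2: large damping is impossible.** We claim that there is no non-integer $\tau$ and no subsequence with $\tau$-good radii $\ell_j'\ge r_j$ at $z_j$ such that
$$\ell_j'\to0\qquad\text{and}\qquad\inf_{r_j\le r\le\ell'_j}\delta(z_j,r)\to\infty.$$
Indeed, Lemma 5.2(ii) holds for all sequences. So every sufficiently small $\tau$-good radius $\ell$ with sufficiently large $\delta$ is followed by another in $[\theta\ell,\ell/2]$. Starting from $\ell_j'$, we would reach a $\tau$-good radius in $[\theta r_j,r_j]$. This gives $m(z_j,2r_j)\le2(2/\theta)^\tau m(z_j,r_j)$, contrary to (5.6).

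**Step 3: the blow-up vanishes to infinite order.** By Step 2 and the first bound in (5.7), $(\delta_j)$ is bounded.

Next, for each non-integer $\tau>\tau_0$ there is $C_\tau$ such that
$$m(z_j,r)\le C_\tau(r/\ell_j)^\tau m(z_j,\ell_j)\qquad\text{for }r_j\le r\le\ell_j.\tag{5.8}$$
Otherwise, along a subsequence, $\tau$-extremal radii $\ell_j'$ above $r_j$ would satisfy $\ell_j'/\ell_j\to0$. The second bound in (5.7) would then contradict Step 2.

Pass to a subsequence along which $r_j/\ell_j$ converges. If the limit is zero, (5.8) gives
$$\limsup_j\|v_j\|_{L^\infty(B_r)}=O(r^\infty).$$
If the limit is positive, (5.6) shows that this $\limsup$ is zero for small $r$.

**Step 4: the contradiction.** Put $\tilde v_j=v_j(4\,\cdot)$. We check (4.1) for this sequence.

- The first bound holds because $\ell_j$ is good and $(\delta_j)$ is bounded.
- The second bound is Lemma 5.2(i).
- The third bound follows from (5.1) and (2.2) when $k\ge N$. When $k<N$, $H_k^j$ is a fixed multiple of a homogeneous part of $P_j$, which is bounded by Lemma 5.2(iii).

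Along a subsequence, each $H_k^j$ converges, and $J_1(\tilde v_j)\to w$ weakly-$\ast$ on every ball. By (5.1), $\int_{|y|>1}|w||y|^{-d-n-N}dy<\infty$, and for $k\ge N+1$,
$$\lim_jH_k^j(x)=\int_{|y|>1}w(y)K_{1,k}(x,y)\,dy.$$
Proposition 4.1 shows that $w$ vanishes near $0$ and that $\int_{\mathbb R^d}w(y)K_{1,k}(\cdot,y)\,dy\equiv0$ for $k\ge N+1$. By Lemma 2.1, $w=0$.

However, by Lemma 5.2(i) and (iii), a subsequence of $\tilde v_j$ converges in $L^1(B_1)$ to some $v\not\equiv0$, and $w=J_1(v)$ in $B_1$. This contradiction proves (5.5).

**Step 5: the remaining assertions.** Fix a non-integer $\tau>1+\log_2C_0$. By (5.5), every $\tau$-extremal radius above $a$ lies in $[a,2C_0a]$. Given a small $r$ and $z\in Q$, take $a=r/(8C_0)$ and such a radius $\ell$, so that $4\ell\le r$. Lemma 5.2(i) holds for all sequences, and hence uniformly for small good radii. With (5.5), it gives
$$\int_{B_r(z)}|u|\ge c\,\ell^d\,m(z,\ell)\ge c\,r^d\,m(z,2r).$$
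This is the first assertion.

Apply it on a compact neighbourhood of $Q$. It shows that $|u|$ satisfies a reverse Hölder inequality on all small cubes near $Q$. Such a weight belongs locally to a Muckenhoupt class $A_t$ with $t<\infty$ [5]. Hence $|u|^{-\gamma}$ is integrable near $Q$ for some $\gamma>0$.

Finally, $u\in C^{0,s}_{\rm loc}(\Omega)$, since $u$ and $f$ are locally bounded [4, Theorem 1.4]. So $|u|\le C\varepsilon^s$ on the $\varepsilon$-neighbourhood of $\{u=0\}\cap Q$. By Chebyshev's inequality, this neighbourhood has measure at most $C\varepsilon^{s\gamma}$. Therefore $\{u=0\}\cap Q$ has upper Minkowski dimension less than $d$. ∎

## 6. Strict monotonicity of the eigenvalues

**Proof of Theorem 1.5:** Write $\Sigma_i=\Sigma(\Omega_i)$ and $I_i(u)=\int g_i|u|^p$. Since $\Sigma_1\subset\Sigma_2$ and $I_1\le I_2$, we have $\lambda_k(\Omega_2,g_2)\le\lambda_k(\Omega_1,g_1)$. Suppose that both equal $1/c$, where $c>0$.

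The functional $I_2$ satisfies the Palais–Smale condition at level $c$ on the $C^1$ manifold $\Sigma_2$. Indeed, along a Palais–Smale sequence, $c(-\Delta)_p^su_j-g_2|u_j|^{p-2}u_j\to0$ in the dual space. The compact embedding into $L^p(\Omega_2)$ and uniform convexity then give a convergent subsequence. In particular, the set $\mathcal K$ of critical points at level $c$ is compact.

We use the symmetric deformation lemma [6]. For each neighbourhood $U$ of $\mathcal K$, it provides $\varepsilon>0$ and an odd continuous map of $\Sigma_2$ into itself that sends $\{I_2\ge c-\varepsilon\}\setminus U$ into $\{I_2\ge c+\varepsilon\}$.

Choose compact symmetric sets $A_j\subset\Sigma_1$ of genus at least $k$ with $\min_{A_j}I_1\to c$. Each neighbourhood $U$ of $\mathcal K$ meets $A_j$ for all large $j$. Otherwise the deformation would produce a compact symmetric set of genus at least $k$ on which $I_2\ge c+\varepsilon$, contradicting the definition of $c$. Hence, along a subsequence, there are $u_j\in A_j$ converging to some $u\in\mathcal K$.

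The limit $u$ is a nontrivial solution of $(-\Delta)^s_pu=c^{-1}g_2|u|^{p-2}u$ in $\Omega_2$, so it is of class (S). It vanishes a.e. in $\Omega_2\setminus\Omega_1$, since each $u_j$ does. Moreover, $I_1(u)\ge c=I_2(u)$, so $u$ also vanishes a.e. in $\{g_1<g_2\}$. One of these two sets has positive measure, which contradicts Theorem 1.2. ∎
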